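\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\underline{u}}
\newcommand{\up}{\overline{u}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Graphical transition layers]{Second order estimate on graphical transition layers and a Bernstein theorem for the Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the level sets of a solution to the singularly perturbed Allen-Cahn equation satisfy a uniform $C^{2,\theta}$ estimate as soon as one of them is a graph. No stability, monotonicity, energy bound or slope bound is assumed. In dimensions $n\leq 8$, and only in these, the estimate is independent of the height of the graph. It follows that an entire solution in $\R^n$, $n\leq 8$, is one dimensional if one of its level sets is an entire graph. The proof places the solution between a monotone supersolution and a monotone subsolution which share the given level set. For the classical potential we also show, in every dimension, that a solution which is monotone along its nodal set is monotone everywhere.
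\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
This paper is concerned with solutions of the singularly perturbed Allen-Cahn equation
\begin{equation}\label{eq eps}
\eps\Delta u_\eps=\frac{1}{\eps}W'(u_\eps),\qquad |u_\eps|<1,
\end{equation}
about which nothing is known except that one level set is a graph. The double well potential $W\in C^\infty([-1,1])$ is assumed to satisfy
\begin{itemize}
\item $W>0$ in $(-1,1)$, $W(\pm1)=W'(\pm1)=0$ and $W''(\pm1)=1$;
\item $0$ is the only critical point of $W$ in $(-1,1)$, and $W''(0)<0$.
\end{itemize}
The classical example is $W(u)=(1-u^2)^2/8$. For $\eps=1$ the equation reads
\begin{equation}\label{eq}
\Delta u=W'(u),\qquad |u|<1.
\end{equation}
Let $g$ be the increasing solution of $g''=W'(g)$ with $g(0)=0$ and $g(\pm\infty)=\pm1$. An entire solution is called \emph{planar} if it equals $g(e\cdot x+c)$ for a unit vector $e$ and a constant $c$.

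Write $x=(x',x_n)\in\R^{n-1}\times\R$, where $n\geq2$. We say that a level set $\{u=t\}$ \emph{is the graph of} a real valued function $f$ if, in the domain of $u$,
\begin{equation}\label{graph}
\{u>t\}=\{x_n>f(x')\}\quad\mbox{and}\quad \{u<t\}=\{x_n<f(x')\}.
\end{equation}
Then $f$ is continuous, but we assume no modulus of continuity. For $H\geq0$ and $0<r\leq1$ put
\[\C_r:=B_r^{n-1}(0)\times(-H-r,H+r).\]

\begin{thm}\label{main}
Let $n\leq 8$ and $\theta,b\in(0,1)$. There are constants $C$ and $\eps_\ast$, depending only on $n,W,\theta$ and $b$, with the following property. Let $H\geq0$ and $\eps\leq\eps_\ast$, and let $u_\eps$ solve \eqref{eq eps} in $\C_1$. Assume that for one value $t\in[-1+b,1-b]$, the level set $\{u_\eps=t\}$ is the graph of a function $f_\eps:B_1^{n-1}(0)\to[-H,H]$.

Then at every $x\in\C_{1/2}$ with $|u_\eps(x)|\leq1-b$ we have $\nabla u_\eps(x)\neq0$, and the level set through $x$ coincides in $B_{1/C}(x)$ with a single graph, over some hyperplane, of $C^{2,\theta}$ norm at most $C$.

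If $n\geq9$, the same holds with $C$ and $\eps_\ast$ depending also on an upper bound for $H$.
\end{thm}

Letting $\eps\to0$ gives two rigidity theorems. The first is the Bernstein theorem for the Allen-Cahn equation.

\begin{coro}\label{coro Bernstein}
Let $n\leq8$ and let $u$ solve \eqref{eq} in $\R^n$. If one level set of $u$ is the graph of a function $F:\R^{n-1}\to\R$, then $u$ is planar.
\end{coro}

\begin{coro}\label{coro linear}
The same is true for every $n$, provided that
\[\liminf_{R\to\infty}\ \frac1R\sup_{|x'|\leq R}|F(x')|<\infty.\]
\end{coro}

In particular, for $n\leq8$, an entire solution whose nodal set meets every vertical line exactly once is planar; see Lemma \ref{lem once}. For the classical potential, and more generally when
\begin{equation}\label{KPP}
W''(s)\geq \frac{W'(s)}{s}\qquad\mbox{for }0<|s|<1,
\end{equation}
there is a complementary result which needs neither an entire graph nor a restriction on the dimension.

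\begin{thm}\label{thm monotone}
Assume \eqref{KPP}, and let $u$ solve \eqref{eq} in $\R^n$. If $\partial_nu\geq0$ on $\{u=0\}$, then either $\partial_nu>0$ in $\R^n$ or $\partial_nu\equiv0$.
\end{thm}

\begin{coro}\label{coro DG}
Let $W(u)=(1-u^2)^2/8$ and $n\leq8$, and let $u$ solve \eqref{eq} in $\R^n$. If $\partial_nu\geq0$ on $\{u=0\}$, then $u$ is planar or independent of $x_n$.
\end{coro}

Corollary \ref{coro DG} uses the resolution of De Giorgi's conjecture in the preprint \cite{OpenAI}. Nothing else in this paper depends on that work.

\begin{rmk}
Let us compare these statements with earlier work.
\begin{itemize}
\item De Giorgi's conjecture asserts that, for the classical potential and $n\leq8$, entire solutions with $\partial_nu>0$ in all of $\R^n$ are planar. It was proved for $n=2$ by Ghoussoub and Gui \cite{GG} and for $n=3$ by Ambrosio and Cabr\'e \cite{AC}. Savin \cite{Savin} proved it for $n\leq 8$ when $u\to\pm1$ as $x_n\to\pm\infty$. Recently the limit condition was removed for $n=4$ in \cite{CFFFS,LLWWWW}, and for $n\leq8$ in \cite{OpenAI}.

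\item For solutions already known to be monotone, Corollary \ref{coro Bernstein} goes back to Savin \cite{Savin} and Farina and Valdinoci \cite{FV}, and linear growth is treated in \cite{Savin}. What is new here is that the hypothesis concerns one interface only, as in Bernstein's problem for minimal graphs.

\item Without monotonicity, the results we know of control the interface at infinity. Solutions with uniform limits $\pm1$ are treated in \cite{BBG,BHM,Farina}, and solutions with nodal set in a half-space by Lee \cite{Lee}. Monotonicity for a globally Lipschitz nodal graph follows from Berestycki, Caffarelli and Nirenberg \cite{BCN}. Lee and Lee \cite{LL} prove a comparison principle for nodal sets with conical asymptotics.

\item Wang and Wei \cite[Corollary 1.2]{WW2} obtained the $C^{2,\theta}$ estimate for finitely many graphs, assuming that the solution is stable, that the gradients of the graphs are uniformly continuous, and that $n\leq10$. For one graph, Theorem \ref{main} removes all three assumptions. First order estimates for Lipschitz layers are due to Caffarelli and C\'ordoba \cite{CC}. The two parts of Theorem \ref{main} correspond to the curvature estimate of Heinz and Simon \cite{Simon} and to the gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM} for minimal graphs.

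\item The bound $n\leq8$ cannot be improved. For $n\geq9$, del Pino, Kowalczyk and Wei \cite{DKW} constructed non-planar solutions whose nodal set is an entire graph. Thus Corollary \ref{coro Bernstein} fails for $n\geq 9$, and the constants in Theorem \ref{main} must depend on $H$.

\item It is essential that there is only one graph. With two or more, the estimate fails for unstable solutions even when $n=2$; see \cite{DKPW} and the discussion in \cite[Section 1]{WW2}.

\item We do not know whether Theorem \ref{thm monotone} holds without \eqref{KPP}, or for a level other than $0$.
\end{itemize}
\end{rmk}

\subsection{Outline of proof}
A graph can be arbitrarily steep, so it may look like a dense family of vertical walls. Hence the hypothesis of Theorem \ref{main} gives no immediate bound on the energy, and no linearized stability. We proceed in three steps.

\medskip\noindent
{\bf Step 1. Monotone envelopes.} In Section \ref{sec prelim} we show that $u_\eps$ is close to $\pm1$ away from the graph. In Section \ref{sec envelopes} we introduce, up to a small truncation,
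\[\lo(x)=\inf_{s\geq0}u_\eps(x+se_n),\qquad \up(x)=\sup_{s\geq0}u_\eps(x-se_n).\]
Both functions are monotone in $x_n$. The first is a supersolution lying \emph{below} $u_\eps$ and the second is a subsolution lying \emph{above} it, so they are useless as barriers. However, by \eqref{graph} they have the same $t$-level set as $u_\eps$. Sliding them vertically shows that each minimizes the energy from one side. This is a one-sided form of the arguments of Ambrosio and Cabr\'e \cite{AC} and Alberti, Ambrosio and Cabr\'e \cite{AAC} for monotone solutions. It yields an energy bound for $u_\eps$ which is independent of $H$.

\medskip\noindent
{\bf Step 2. The limit interface.} Because they share a level set, the two envelopes converge to the same sharp interface. This interface minimizes area from one side because of $\lo$, and from the other side because of $\up$. In Section \ref{sec limit} we deduce that it is area minimizing and smooth. The restriction on the dimension or on the height is used only here.

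\medskip\noindent
{\bf Step 3. Multiplicity one.} In Section \ref{sec multiplicity} we prove that neither envelope carries excess energy. The potential energy of $u_\eps$ is bounded by a function of $\up$ plus a function of $\lo$, and this bound turns out to be asymptotically exact. Hence $u_\eps$ converges with multiplicity one, and the regularity theory for a single layer \cite{Wang,WW1,WW2} applies.

\medskip
Theorem \ref{thm monotone} is proved in Section \ref{sec monotone} by an independent argument. Section \ref{sec proofs} collects the proofs of the main results.

We write
\[e_\eps(v):=\frac\eps2|\nabla v|^2+\frac1\eps W(v),\qquad \sigma_0:=\int_{-1}^1\sqrt{2W(s)}\,ds,\]
and $v\wedge w=\min\{v,w\}$, $v\vee w=\max\{v,w\}$. For a set $E$ of locally finite perimeter and a continuous $\zeta\geq0$ with compact support, $P_\zeta(E):=\int\zeta\,d|D1_E|$. Unless stated otherwise, positive constants $C$ and $c$, and the meaning of ``$\eps$ small'', depend only on $n$, $W$ and $b$. They never depend on $H$.

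\section{Preliminary analysis}\label{sec prelim}

The assumptions on $W$ imply that $W$ increases on $[-1,0]$ and decreases on $[0,1]$, that $W(s)$ is comparable to $(1-|s|)^2$, and that $|W'(s)|\leq C(1-|s|)$. The substitution
\begin{equation}\label{reflection}
u(x',x_n)\mapsto-u(x',-x_n),\qquad W(s)\mapsto W(-s),\qquad t\mapsto -t,\qquad f\mapsto -f
\end{equation}
preserves all our hypotheses and exchanges the two phases.

\subsection{Behavior away from the graph}
We need three elementary facts about \eqref{eq}.

\begin{lem}\label{lem Harnack}
If $v$ solves \eqref{eq} in $B_{L+1}(x)$ with $L\geq1$, then
\[\sup_{B_L(x)}(1\pm v)\leq C(L)\,(1\pm v(x))\qquad\mbox{and}\qquad|\nabla v(x)|\leq C(1-|v(x)|).\]
\end{lem}
\begin{proof}
Each of the positive functions $\phi=1\pm v$ satisfies $|\Delta\phi|\leq C\phi$. Apply Harnack's inequality and the interior gradient estimate.
\end{proof}

\begin{lem}\label{lem positive}
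For each $\beta>0$ there is $L$ such that every positive solution $v$ of \eqref{eq} in $B_L(x)$ satisfies $v(x)>1-\beta$.
\end{lem}
\begin{proof}
Let $m_L$ be the infimum of $v(0)$ over all positive solutions in $B_L(0)$. It is nondecreasing in $L$. Suppose that its limit $m$ is less than $1$, and take positive solutions $v_k$ in $B_k(0)$ with $v_k(0)\to m$. A subsequence converges in $C^2_{loc}$ to an entire solution $v$ with $v\geq m=v(0)$. Hence $W'(m)=\Delta v(0)\geq0$, which forces $m=0$. By Harnack's inequality, a subsequence of $v_k/v_k(0)$ then converges to a positive entire solution of $\Delta\phi=W''(0)\phi$. This is impossible because $W''(0)<0$.
\end{proof}

The third fact is an instance of the sliding method of \cite{BCN}. Its proof is given in Appendix \ref{sec barrier}.

\begin{lem}\label{lem sliding}
For $a\in(-1,1)$ and $\beta>0$ there are $\beta'\in(0,\beta)$ and $L>0$ with the following property. Let $\Omega$ be a connected set. Let $v$ solve \eqref{eq}, with $v>a$, on a neighborhood of the balls $\overline{B_L(x)}$, $x\in\Omega$. If $v>1-\beta'$ on one of these balls, then $v>1-\beta'$ on $\Omega$.
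\end{lem}

From now until the end of Section \ref{sec envelopes}, $u=u_\eps$ and $f=f_\eps$ are as in Theorem \ref{main}, in any dimension, and $\eps$ is small. Let $\Gamma$ be the graph of $f$ and put
\[D(x):=\min\{\operatorname{dist}(x,\Gamma),1/32\}.\]
By Lemma \ref{lem Harnack},
\begin{equation}\label{gradient}
\eps|\nabla u|\leq C(1-|u|)\qquad\mbox{in }\C_{7/8}.
\end{equation}

\begin{prop}\label{prop decay}
There is $c_0>0$ such that, in $\C_{7/8}$,
\[1-u\leq Ce^{-c_0D/\eps}\quad\mbox{above }\Gamma,\qquad 1+u\leq Ce^{-c_0D/\eps}\quad\mbox{below }\Gamma.\]
\end{prop}
\begin{proof}
By \eqref{reflection} we may assume $t\geq0$. Fix $\beta\in(0,b)$ such that $W''(s)\geq1/2$ for $|s|\geq1-\beta$. We claim that there is $L$ such that, at points of $\C_{15/16}$ whose distance to $\Gamma$ exceeds $L\eps$, we have $u>1-\beta$ above $\Gamma$ and $u<-1+\beta$ below $\Gamma$.

Given the claim, let $x\in\C_{7/8}$ with $D(x)>L\eps$. In the ball of radius $D(x)-L\eps$ centered at $x$ we have $\eps^2\Delta(1-|u|)\geq\frac12(1-|u|)$. Comparison with the radial solution of the corresponding linear equation gives the proposition.

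Above $\Gamma$ we have $u>0$, so the claim follows from Lemma \ref{lem positive}. Below $\Gamma$ we only know that $u<t\leq1-b$. Let $\beta_1<\beta$ and $L_1$ be given by Lemma \ref{lem sliding} for $-u$, with $a=-1+b$. By Lemma \ref{lem Harnack} there is $\beta_2>0$ such that $u(x_0)\leq-1+\beta_2$ implies $u<-1+\beta_1$ on $\overline{B_{L_1\eps}(x_0)}$.

There exists such a point $x_0$ in $\C_{31/32}$. Otherwise we apply Lemma \ref{lem sliding} to $u$, with $a=-1+\beta_2$ and $\Omega=\C_{15/16}$. The starting ball can be centered at $(0,H+1/2)$, by Lemma \ref{lem positive}. We would get $u>1-\beta>t$ in $\C_{15/16}$, although this cylinder meets $\Gamma$.

Now let $\Omega$ be the set of $x\in\C_{31/32}$ such that $\overline{B_{L_1\eps}(x)}$ lies strictly below $\Gamma$. It contains $x_0$. It is connected, because it contains $\C_{31/32}\cap\{x_n<-H-1/2\}$ and is preserved by moving downward inside $\C_{31/32}$. Lemma \ref{lem sliding} gives $u<-1+\beta_1$ on $\Omega$, which proves the claim.
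\end{proof}

\subsection{Results on the singular limit}
We will use the following known theorems. In each of them $U\subset\R^n$ is a bounded Lipschitz domain and $\eps_i\to0$.

\begin{thm}[Modica and Mortola, see \cite{Modica}]\label{thm MM}
\
\begin{itemize}
\item[(i)] If $v_i:U\to[-1,1]$ and $\int_Ue_{\eps_i}(v_i)$ is bounded, then a subsequence converges in $L^1(U)$ to $2\cdot1_E-1$ for a set $E$ of finite perimeter. Along it, $\liminf\int\zeta e_{\eps_i}(v_i)\geq\sigma_0P_\zeta(E)$ for all $0\leq\zeta\in C_c(U)$.
\item[(ii)] If $F$ has finite perimeter in $U$, there are Lipschitz functions $w_i:U\to[-1,1]$ converging in $L^1(U)$ to $2\cdot1_F-1$, with $\int\zeta e_{\eps_i}(w_i)\to\sigma_0P_\zeta(F)$ for all such $\zeta$.
\end{itemize}
\end{thm}

\begin{thm}[{Hutchinson and Tonegawa \cite[Theorem 1]{HT}}]\label{thm HT}
Let $u_i$ solve \eqref{eq eps} in $U$ with $\eps=\eps_i$ and bounded energy, and let $e_{\eps_i}(u_i)\,dx\rightharpoonup\mu$. Then $2\eps_i^{-1}W(u_i)\,dx\rightharpoonup\mu$, and $|u_i|\to1$ locally uniformly in $U\setminus\operatorname{spt}\mu$.
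\end{thm}

\begin{thm}[Wang \cite{Wang}, Wang and Wei \cite{WW1}]\label{thm single}
In Theorem \ref{thm HT}, suppose that $\mu=\sigma_0\mathcal{H}^{n-1}\lfloor\Sigma$ for a smooth embedded minimal hypersurface $\Sigma$ of $U$. Let $x_0\in\Sigma$ and $\theta,b\in(0,1)$. Then there is $r>0$ such that the following holds for all large $i$. The gradient of $u_i$ does not vanish in $B_r(x_0)\cap\{|u_i|\leq1-b\}$. For $|s|\leq1-b$, the set $\{u_i=s\}$ coincides in $B_r(x_0)$ with a graph over $T_{x_0}\Sigma$ whose $C^{2,\theta}$ norm is bounded independently of $i$ and $s$.
\end{thm}

Theorem \ref{thm single} holds in all dimensions and does not require stability. The first order estimate is the Allard type theorem of \cite{Wang}. The second order estimate is the case of one layer in \cite{WW1}; compare \cite[Proposition 6.1]{WW2}, where the interaction term is then absent, and \cite[Section 5]{CM}.

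\section{Monotone envelopes}\label{sec envelopes}

\subsection{Definition}
Let $\eta:=e^{-c_0/(64\eps)}$. By Proposition \ref{prop decay}, in $\C_{7/8}$ we have
\begin{equation}\label{caps}
u>1-\eta\quad\mbox{if }x_n\geq H+\tfrac12,\qquad u<-1+\eta\quad\mbox{if }x_n\leq-H-\tfrac12.
\end{equation}
For $|x'|<7/8$ define
\begin{align*}
\lo(x)&:=(1-\eta)\wedge\inf\big\{u(x',y):\ x_n\leq y<H+\tfrac78\big\},&&x_n>-H-\tfrac78,\\
\up(x)&:=(-1+\eta)\vee\sup\big\{u(x',y):\ -H-\tfrac78<y\leq x_n\big\},&&x_n<H+\tfrac78,
\end{align*}
where $\inf\emptyset=+\infty$ and $\sup\emptyset=-\infty$. Both functions are nondecreasing in $x_n$, and $\lo=1-\eta$ for $x_n\geq H+1/2$. The substitution \eqref{reflection} exchanges them, so each statement below needs a proof only for $\lo$.

\begin{lem}\label{lem envelope}
The envelopes are Lipschitz and have the following properties.
\begin{itemize}
\item[(i)] In $\C_{7/8}$ we have $\lo\leq u\leq\up$, and $\lo-t$, $u-t$, $\up-t$ have the same sign.
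\item[(ii)] $\eps|\nabla v|\leq C(1-|v|)$ almost everywhere, for $v=\lo$ and $v=\up$.
\item[(iii)] In the sense of distributions,
\[\eps^2\Delta\lo\leq W'(\lo)+C\eta,\qquad \eps^2\Delta\up\geq W'(\up)-C\eta.\]
\end{itemize}
\end{lem}
\begin{proof}
By \eqref{caps}, $u\wedge(1-\eta)$ extends by the constant $1-\eta$ to a Lipschitz function on the domain of $\lo$. The envelope $\lo$ is the infimum of its translates, so it is Lipschitz.

If $\lo(x)<1-\eta$, the infimum is attained at a point $x+se_n$ with $s\geq0$ and $x_n+s<H+1/2$. Then $\lo\leq u(\cdot+se_n)$ near $x$, with equality at $x$. If $\lo(x)=1-\eta$, then $x$ is a maximum point of $\lo$. Thus, at every point, $\lo$ is touched from above by a translate of $u$ or by the constant $1-\eta$.

If $x$ lies above $\Gamma$, so does $x+se_n$, and hence $\lo(x)>t$. If $x\in\Gamma$, then $\lo(x)=t$. If $x$ lies below $\Gamma$, then $\lo(x)\leq u(x)<t$. This proves (i).

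At a point of differentiability, $\nabla\lo$ equals the gradient of the touching function. So (ii) follows from \eqref{gradient}.

Finally, a smooth function touching $\lo$ from below at $x$ also touches that translate or constant from below. Since $|W'(1-\eta)|\leq C\eta$, the inequality in (iii) holds in the viscosity sense. Its right hand side is Lipschitz, so it also holds in the sense of distributions.
\end{proof}

\subsection{One-sided minimality}

\begin{prop}\label{prop one sided}
Let $0\leq\zeta\in C_c^1(\C_{7/8})$, and let $w$ be Lipschitz on a neighborhood of $\operatorname{spt}\zeta$, with $|w|\leq1$. Then
\begin{align}
\int\zeta\, e_\eps(\lo\wedge w)&\leq\int\zeta\, e_\eps(w)+C\int|\nabla\zeta|\,(w-\lo)^++\frac{C\eta}{\eps}\int\zeta,\label{lower}\\
\int\zeta\, e_\eps(\up\vee w)&\leq\int\zeta\, e_\eps(w)+C\int|\nabla\zeta|\,(\up-w)^++\frac{C\eta}{\eps}\int\zeta.\label{upper}
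\end{align}
\end{prop}
\begin{proof}
For $z\geq0$ put $v_z:=\lo(\cdot+ze_n)$, $a_z:=v_z\wedge w$ and $J(z):=\int\zeta e_\eps(a_z)$. Fix $h>0$ and let $\varphi:=a_{z+h}-a_z$. By monotonicity and Lemma \ref{lem envelope}(ii),
\[0\leq\varphi\leq Ch/\eps.\]
On the open set $\{\varphi>0\}$ we have $a_z=v_z$, while $\nabla\varphi=0$ almost everywhere on $\{\varphi=0\}$. Since the gradient term is convex and $W''$ is bounded,
\[J(z+h)-J(z)\geq\int\zeta\Big(\eps\nabla v_z\cdot\nabla\varphi+\frac1\eps W'(v_z)\varphi\Big)-\frac{C}{\eps}\int\zeta\varphi^2.\]
Test Lemma \ref{lem envelope}(iii), written for $v_z$, with $\zeta\varphi\geq0$, and use $\eps|\nabla v_z|\leq C$. This gives
\[J(z+h)-J(z)\geq-C\int\Big(|\nabla\zeta|+\frac{\eta}{\eps}\zeta+\frac{h}{\eps^2}\zeta\Big)(a_{z+h}-a_z).\]

Let $Z:=2H+2$, so that $v_Z=1-\eta$ on $\operatorname{spt}\zeta$. Take $h=Z/N$ and sum over $z=0,h,\dots,Z-h$. The last factor telescopes to $a_Z-a_0\leq(w-\lo)^+\leq2$. Letting $N\to\infty$, we obtain
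\[J(0)\leq J(Z)+C\int|\nabla\zeta|\,(w-\lo)^++\frac{C\eta}{\eps}\int\zeta.\]
Since $J(Z)\leq\int\zeta e_\eps(w)+\eps^{-1}W(1-\eta)\int\zeta$, this proves \eqref{lower}.
\end{proof}

The length $Z$ of the slide has disappeared from the estimate. This is why our bounds are independent of $H$.

\subsection{Energy estimate}
Either envelope alone controls the energy of $u$. We write $K_\rho$ for the $\rho$-neighborhood of a set $K$.

\begin{lem}\label{lem compare}
Let $K\subset\C_{3/4}$ be measurable and $\eps\leq\rho\leq1/32$. For $v=\lo$ and for $v=\up$,
\[\int_Ke_\eps(u)\leq C\int_{K_{2\rho}}e_\eps(v)+\frac{C}{\eps}e^{-c_0\rho/\eps}|K|.\]
\end{lem}
\begin{proof}
By \eqref{gradient} and Proposition \ref{prop decay}, $e_\eps(u)\leq C\eps^{-1}e^{-c_0D/\eps}$. The points with $D\geq\rho$ account for the last term.

If $x\in K$ and $D(x)<\rho$, let $y\in\Gamma$ be a nearest point. By Lemma \ref{lem envelope}, $v(y)=t$ and $W(v)\geq c$ in $B_{c\eps}(y)\subset K_{2\rho}$. Therefore
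\[e^{-c_0D(x)/\eps}\leq C\eps^{-n}\int_{K_{2\rho}}W(v(y))\,e^{-c_0|x-y|/\eps}\,dy.\]
Divide by $\eps$, integrate in $x$ and use Fubini's theorem.
\end{proof}

\begin{coro}\label{coro energy}
For every $z\in\R$,
\[\int_{\C_{3/4}\cap\{|x_n-z|<1\}}\big[e_\eps(u)+e_\eps(\lo)+e_\eps(\up)\big]\leq C.\]
\end{coro}
\begin{proof}
Choose $\zeta$ equal to $1$ on $\C_{13/16}\cap\{|x_n-z|<2\}$, with $\int(\zeta+|\nabla\zeta|)\leq C$. Take $w=1$ in \eqref{lower} and $w=-1$ in \eqref{upper}. Then apply Lemma \ref{lem compare} with $\rho=1/32$.
\end{proof}

\section{The limit interface}\label{sec limit}

In this section and the next we consider a sequence $u_i$ satisfying the hypotheses of Theorem \ref{main}, with parameters $\eps_i\to0$, $H_i$ and $t_i\in[-1+b,1-b]$. We assume that
\begin{equation}\label{alternative}
n\leq8\qquad\mbox{or}\qquad\sup_iH_i<\infty.
\end{equation}
Given heights $z_i$ with $|z_i|\leq H_i+1/2$, we translate each $u_i$ vertically so that the height $z_i$ becomes $0$, and keep the same notation. We write $\lo_i,\up_i$ for the envelopes and $e_i=e_{\eps_i}$.

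After passing to a subsequence, $t_i\to t$, and the translated cylinders $\C_{3/4}$ converge to
\[\U=B_{3/4}^{n-1}(0)\times I,\]
where $I\supset(-1/4,1/4)$ is an open interval, possibly unbounded. By Corollary \ref{coro energy} we may assume that $e_i(u_i)\,dx\rightharpoonup\mu$ in $\U$. By Theorem \ref{thm MM} we may also assume that each of $\lo_i,u_i,\up_i$ converges in $L^1_{loc}(\U)$ to a function with values $\pm1$. The three limits coincide, by Lemma \ref{lem envelope}(i). Hence
\begin{equation}\label{common limit}
\lo_i,\ u_i,\ \up_i\ \to\ 2\cdot1_E-1\qquad\mbox{in }L^1_{loc}(\U)
\end{equation}
for one set $E$ of locally finite perimeter. The function $1_E$ is nondecreasing in $x_n$. Let $\Sigma$ be the support of $|D1_E|$ in $\U$.

\begin{prop}\label{prop minimizing}
The set $E$ minimizes perimeter under compactly supported perturbations in $\U$.
\end{prop}
\begin{proof}
Let $F$ have locally finite perimeter and agree with $E$ outside a compact set $K\subset\U$. Choose $0\leq\zeta\in C_c^1(\U)$ equal to $1$ near $K$. Let $w_i$ be given by Theorem \ref{thm MM}(ii) for $F$, on a neighborhood of $\operatorname{spt}\zeta$.

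Since $F=E$ on the support of $\nabla\zeta$, the last two terms in \eqref{lower} and in \eqref{upper} tend to zero. Moreover, $\lo_i\wedge w_i$ converges to $2\cdot1_{E\cap F}-1$, and $\up_i\vee w_i$ converges to $2\cdot1_{E\cup F}-1$. Theorem \ref{thm MM}(i) gives
\[P_\zeta(E\cap F)\leq P_\zeta(F),\qquad P_\zeta(E\cup F)\leq P_\zeta(F).\]
Applying the first inequality to $E\cup F$ in place of $F$, and then the second, we get
\[P_\zeta(E)\leq P_\zeta(E\cup F)\leq P_\zeta(F).\qedhere\]
\end{proof}

The next statement is classical.

\begin{prop}\label{prop smooth}
Under \eqref{alternative}, $\Sigma$ is a smooth embedded minimal hypersurface, possibly empty.
\end{prop}
\begin{proof}
Suppose first that $H_i$ is bounded. Then $E=\{x_n>f_\infty(x')\}$, where $f_\infty\in BV_{loc}$ takes values in a compact subinterval of $I$. Truncating competitors to this subinterval, we see from Proposition \ref{prop minimizing} that $f_\infty$ is a local minimizer of $\int\sqrt{1+|Df|^2}$. Such minimizers are smooth, by the gradient estimate of \cite{BDM}; see \cite[Chapter 14]{Giusti}.

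If $n\leq7$, every perimeter minimizing boundary is smooth \cite{Simons,Giusti}. If $n=8$, we argue as De Giorgi and Simons did for Bernstein's problem. A tangent cone at a singular point would be a non-flat minimizing cone with a smooth connected link. By the monotonicity of $1_E$, its unit normal can be oriented so that $\nu_n\geq0$. The function $\nu_n$ is homogeneous of degree zero, so it satisfies $\Delta\nu_n+|A|^2\nu_n=0$ on the link, where $A$ is the second fundamental form.

By the strong maximum principle, either $\nu_n>0$ or $\nu_n\equiv0$. In the first case, integration over the link gives $A\equiv0$. In the second, the cone is invariant under vertical translations and hence is singular along a line. Both are impossible.
\end{proof}

From now on we take $E$ to be open, with $\partial E\cap\U=\Sigma$.

\section{Multiplicity one}\label{sec multiplicity}

The aim of this section is the following identity.

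\begin{prop}\label{prop multiplicity}
We have $\mu=\sigma_0\mathcal{H}^{n-1}\lfloor\Sigma$.
\end{prop}

\subsection{Absence of hidden interfaces}

\begin{lem}\label{lem hidden}
The measure $\mu$ is supported in $\Sigma$. For each compact $K\subset\U\setminus\Sigma$ there is $c_K>0$ such that, for large $i$,
\begin{equation}\label{exp small}
|u_i-(2\cdot1_E-1)|\leq Ce^{-c_K/\eps_i}\qquad\mbox{on }K.
\end{equation}
\end{lem}
\begin{proof}
Let $B\Subset\U\setminus\Sigma$ be a ball. If $B\subset E$, take $w=1$ and $0\leq\zeta\in C_c^1(B)$ in \eqref{lower}. By \eqref{common limit},
\[\int\zeta e_i(\lo_i)\leq C\int|\nabla\zeta|\,(1-\lo_i)+o(1)\to0.\]
If $B\cap E=\emptyset$, then \eqref{upper} with $w=-1$ shows in the same way that $\int\zeta e_i(\up_i)\to0$. In both cases Lemma \ref{lem compare} gives $\mu(B)=0$.

By Theorem \ref{thm HT} and \eqref{common limit}, $u_i\to2\cdot1_E-1$ locally uniformly in $\U\setminus\Sigma$. So the level sets $\{u_i=t_i\}$ eventually avoid a fixed neighborhood of $K$. Now \eqref{exp small} follows from Proposition \ref{prop decay}.
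\end{proof}

If $\Sigma=\emptyset$, this proves Proposition \ref{prop multiplicity}. Otherwise fix $0\leq\zeta\in C_c^1(\U)$ and put
\[P:=P_\zeta(E)=\int_\Sigma\zeta\,d\mathcal{H}^{n-1}.\]

\subsection{Energy of the envelopes}

\begin{lem}\label{lem optimal}
For $v_i=\lo_i$ and for $v_i=\up_i$, we have $\limsup\int\zeta e_i(v_i)\leq\sigma_0P$.
\end{lem}
\begin{proof}
By \eqref{reflection} it suffices to treat $\lo_i$. Let $d$ be the signed distance to $\Sigma$, positive in $E$. For small $\delta>0$ take
\[w_i:=g\Big(\frac{d+\delta}{\eps_i}\Big).\]
The coarea formula and the smoothness of $\Sigma$ give
\[\lim_{i\to\infty}\int\zeta e_i(w_i)=\sigma_0\int_{\{d=-\delta\}}\zeta\,d\mathcal{H}^{n-1}=\sigma_0P+O(\delta).\]
By \eqref{common limit},
\[\lim_{i\to\infty}\int|\nabla\zeta|\,(w_i-\lo_i)^+=2\int_{\{-\delta<d<0\}}|\nabla\zeta|=O(\delta).\]
Here $O(\delta)$ may depend on $\zeta$ and $\Sigma$. Hence \eqref{lower} yields
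\[\limsup\int\zeta e_i(\lo_i\wedge w_i)\leq\sigma_0P+O(\delta).\]

It remains to bound the energy of $\lo_i$ on $\{\lo_i>w_i\}\cap\operatorname{spt}\zeta$. At points of this set with $d\leq-\delta/2$, we have $1+\lo_i\leq1+u_i$, which is exponentially small in $1/\eps_i$ by \eqref{exp small}. At the other points, $1-\lo_i<1-w_i$ is exponentially small. By Lemma \ref{lem envelope}(ii), $e_i(\lo_i)\to0$ uniformly on this set. Letting $\delta\to0$ completes the proof.
\end{proof}

A sequence with no excess energy must distribute its values as $g$ does.

\begin{lem}\label{lem distribution}
For $v_i=\lo_i$ and for $v_i=\up_i$, and for every interval $J\subset[-1,1]$,
\[\lim_{i\to\infty}\int_{\{v_i\in J\}}\zeta\,\frac{2W(v_i)}{\eps_i}=P\int_J\sqrt{2W(s)}\,ds.\]
\end{lem}
\begin{proof}
Put $G_J(s):=\int_{J\cap[-1,s]}\sqrt{2W}$. Then $G_J(v_i)\to G_J(1)1_E$ in $L^1_{loc}$. Lower semicontinuity of the total variation gives
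\begin{equation}\label{lsc}
\liminf\int_{\{v_i\in J\}}\zeta\sqrt{2W(v_i)}\,|\nabla v_i|\geq P\int_J\sqrt{2W}.
\end{equation}
Add \eqref{lsc} for $J$ and for the components of $[-1,1]\setminus J$. Compare the result with Lemma \ref{lem optimal}, using the identity
\[e_i(v_i)=\sqrt{2W(v_i)}\,|\nabla v_i|+\frac12\Big(\sqrt{\eps_i}\,|\nabla v_i|-\sqrt{2W(v_i)/\eps_i}\Big)^2.\]
We find that \eqref{lsc} holds as a limit with equality, and that the integral of $\zeta$ times the square tends to zero. By the Cauchy-Schwarz inequality and the energy bound, it follows that
\[\int\zeta\,\Big|\frac{2W(v_i)}{\eps_i}-\sqrt{2W(v_i)}\,|\nabla v_i|\Big|\to0.\]
The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop multiplicity}}
We have
\[W(s)=W(s\wedge0)+W(s\vee0)-W(0),\]
where the first term is nondecreasing in $s$ and the second is nonincreasing. Define
\[\psi_i^1(s):=W(s\wedge0)-W(0)1_{\{s>t_i\}},\qquad\psi_i^2(s):=W(s\vee0)-W(0)1_{\{s\leq t_i\}}.\]
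Since $\lo_i\leq u_i\leq\up_i$ and $\{\up_i>t_i\}=\{\lo_i>t_i\}$,
\begin{equation}\label{splitting}
W(u_i)\leq W(\up_i\wedge0)+W(\lo_i\vee0)-W(0)=\psi_i^1(\up_i)+\psi_i^2(\lo_i).
\end{equation}

Let $\psi^1,\psi^2$ be defined in the same way with $t$ in place of $t_i$. Note that $\psi^1+\psi^2=W$. On $(-1,-1+b)$ we have $\psi_i^1=W$ and $\psi_i^2=0$, while on $(1-b,1)$ we have $\psi_i^1=0$ and $\psi_i^2=W$. Hence the quotients $\psi_i^k/W$ are uniformly bounded. Outside any neighborhood of $t$, they coincide for large $i$ with the continuous functions $\psi^k/W$.

The limit measure $P\sqrt{2W}\,ds$ in Lemma \ref{lem distribution} has no atoms, so we can pass to the limit in \eqref{splitting}. Together with Theorem \ref{thm HT}, this gives
\[\int\zeta\,d\mu=\lim_{i\to\infty}\int\zeta\,\frac{2W(u_i)}{\eps_i}\leq P\int_{-1}^1\frac{\psi^1+\psi^2}{W}\sqrt{2W}\,ds=\sigma_0P.\]
The opposite inequality is Theorem \ref{thm MM}(i). Since $\zeta$ is arbitrary, the proposition is proved. \qed

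\section{Monotonicity}\label{sec monotone}

In this section $u$ is an entire solution of \eqref{eq}, and \eqref{KPP} is assumed. We divide by $u$ in the positive phase, as in the uniqueness argument of Brezis and Oswald \cite{BO}. The difficulty is that $u$ may be very small on large parts of this phase, so the resulting equation need not be coercive. We recover coercivity from the failure of monotonicity itself: on the set where $-\partial_nu>\kappa u$, the weight $u^2$ supports a Hardy inequality with constant $\kappa^2$.

\begin{prop}\label{prop Hardy}
If $\partial_nu\geq0$ on $\{u=0\}$, then $\partial_nu\geq0$ in $\Omega:=\{u>0\}$.
\end{prop}
\begin{proof}
Fix $\kappa>0$ and put
\[\omega:=-\partial_nu-\kappa u,\qquad q:=\frac{W'(u)}{u}.\]
Both functions are bounded in $\Omega$, and $\omega\leq0$ on $\partial\Omega$. We have $\Delta u=qu$ and $\Delta\partial_nu=W''(u)\partial_nu$. In $\Omega\cap\{\omega>0\}$ we have $-\partial_nu>0$, so \eqref{KPP} gives
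\begin{equation}\label{sub}
\Delta\omega=q\omega+\big(W''(u)-q\big)(-\partial_nu)\geq q\omega.
\end{equation}

For $\delta>0$ and $\zeta\in C_c^1(\R^n)$, let $\omega_\delta:=(\omega-\delta)^+1_\Omega$ and $v:=\omega_\delta\zeta$. Then $v$ is Lipschitz with compact support in $\Omega$. Testing \eqref{sub} with $\omega_\delta\zeta^2$ gives
\begin{equation}\label{Cacc}
\int\big(|\nabla v|^2+qv^2\big)\leq\int\omega_\delta^2|\nabla\zeta|^2+C\delta\int\omega_\delta\zeta^2.
\end{equation}
On the other hand, since $\Delta u=qu$, an integration by parts shows that
\[\int\big(|\nabla v|^2+qv^2\big)=\int\Big|\nabla v-v\frac{\nabla u}{u}\Big|^2\geq\int\Big(\partial_nv-v\frac{\partial_nu}{u}\Big)^2.\]
On the support of $v$ we have $-\partial_nu/u>\kappa$. Since $\int v\,\partial_nv=0$,
\[\int v\Big(\partial_nv-v\frac{\partial_nu}{u}\Big)\geq\kappa\int v^2.\]
By the Cauchy-Schwarz inequality, the left hand side of \eqref{Cacc} is therefore at least $\kappa^2\int v^2$. Letting $\delta\to0$, we obtain
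\[\kappa^2\int_\Omega(\omega^+)^2\zeta^2\leq\int_\Omega(\omega^+)^2|\nabla\zeta|^2.\]

Because $\omega$ is bounded, by approximation we may take $\zeta=e^{-\kappa|x|/2}$. For this choice $|\nabla\zeta|^2=\kappa^2\zeta^2/4$, so $\omega^+\equiv0$ in $\Omega$. Thus $\partial_nu\geq-\kappa u$ in $\Omega$ for every $\kappa>0$.
\end{proof}

\section{Proof of main results}\label{sec proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem fails. Then there are solutions $u_i$ with $\eps_i\to0$, satisfying \eqref{alternative}, and points $x_i\in\C_{1/2}$ with $|u_i(x_i)|\leq1-b$, at which the conclusion fails with $C=i$.

Apply Sections \ref{sec limit} and \ref{sec multiplicity}, taking $z_i$ to be the last coordinate of $x_i$. After the translation and along a subsequence, $x_i\to x_\infty\in\U$. By Lemma \ref{lem hidden}, $x_\infty\in\Sigma$. Propositions \ref{prop smooth} and \ref{prop multiplicity} verify the hypotheses of Theorem \ref{thm single} near $x_\infty$. That theorem gives the desired conclusion at $x_i$ with a constant independent of $i$, a contradiction.
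\end{proof}

\begin{proof}[Proof of Corollaries \ref{coro Bernstein} and \ref{coro linear}]
Let $\{u=t\}$ be the graph of $F$. Fix $x\in\R^n$, and choose $b$ so that $|t|\leq1-b$ and $|u(x)|\leq1-b$. For large $R$, apply Theorem \ref{main} to $u(R\,\cdot)$, with
\[\eps=\frac1R,\qquad H=\frac1R\sup_{|x'|\leq R}|F(x')|.\]
The number $H$ is finite because $F$ is continuous. In Corollary \ref{coro linear} we use a sequence $R\to\infty$ along which $H$ is bounded.

In both cases $\nabla u(x)\neq0$, and the second fundamental form at $x$ of the level set through $x$ is at most $C/R$, with $C$ independent of $R$. Hence it vanishes. Since $x$ is arbitrary, every level set is a union of hyperplanes. Distinct ones are disjoint, and therefore parallel.

So $u=U(e\cdot x)$ for a unit vector $e$, with $U'>0$ and $U''=W'(U)$. The limits of $U$ at $\pm\infty$ are distinct critical points of $W$ at which $W$ takes the same value. They are therefore $\pm1$, and $U$ is a translate of $g$.
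\end{proof}

\begin{proof}[Proof of Theorem \ref{thm monotone} and Corollary \ref{coro DG}]
By Proposition \ref{prop Hardy} and \eqref{reflection}, $\partial_nu\geq0$ in $\R^n$. The strong maximum principle for $\partial_nu$ gives Theorem \ref{thm monotone}.

The classical potential satisfies \eqref{KPP}. The theorem of \cite{OpenAI} states that every solution $u:\R^8\to(-1,1)$ of $\Delta u=u^3-u$ with an everywhere positive directional derivative is a planar heteroclinic. After a dilation, and after adding dummy variables if $n<8$, it gives Corollary \ref{coro DG}.
\end{proof}

We finish by checking that, for the nodal set, the sign condition in \eqref{graph} is automatic.

\begin{lem}\label{lem once}
Let $u$ solve \eqref{eq} in $\R^n$. If every line parallel to $e_n$ meets $\{u=0\}$ exactly once, then \eqref{graph} holds with $t=0$, after replacing $x_n$ by $-x_n$ if necessary.
\end{lem}
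\begin{proof}
By the strong maximum principle, $u$ takes both signs in every neighborhood of a zero $x$. If $u(x+e_n)$ and $u(x-e_n)$ had the same sign, some nearby vertical line would therefore contain two zeros. So $u$ changes sign on each vertical line. The direction of this change is locally constant in $x'$, and hence constant.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem sliding}}\label{sec barrier}

Choose $\beta'\in(0,\beta)$ so small that $m:=1-\beta'$ satisfies $m>a\vee0$ and $W(m)<W(a)$. Then $W>W(m)$ on $[a,m)$ and $W'(m)<0$. Hence, for a small $\lambda>0$, the function
\[h(s):=W(s)-W(m)-\lambda(m-s)\]
is positive on $[a,m)$ and has a simple zero at $m$.

The solution of $\gamma'=\sqrt{2h(\gamma)}$ with $\gamma(0)=a$ reaches $m$ at a finite time $\ell$, with $\gamma'(\ell)=0$. On $(0,\ell)$ it satisfies $\gamma''=W'(\gamma)+\lambda$. Extend it by the constant $m$ to $[\ell,\infty)$. Choose $L>\ell$ so large that $(n-1)\max\gamma'\leq\lambda(L-\ell)$, and put
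\[\Phi(y):=\gamma(L-|y|),\qquad|y|\leq L.\]
Then $\Phi\in C^{1,1}$ and $\Delta\Phi\geq W'(\Phi)$ almost everywhere. Moreover, $\Phi=a$ on $\partial B_L(0)$ and $\max\Phi=\Phi(0)=m$.

Consider the set of $x\in\Omega$ such that $v>\Phi(\cdot-x)$ on $\overline{B_L(x)}$. It is nonempty by assumption, and relatively open by continuity. It is relatively closed by the strong maximum principle, because $v>a$ on $\partial B_L(x)$. Hence it is all of $\Omega$, and $v(x)>\Phi(0)=1-\beta'$ for every $x\in\Omega$. \qed

\end{document}
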